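\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H^3}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Zariski dense Anosov representations in a fixed Lie group\\
for all closed hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is a simple Lie group of higher rank that contains the fundamental group of every closed orientable hyperbolic three-manifold as a discrete and Zariski dense subgroup. One can take $SO(3n,\C)$ with $n$ odd or $Sp(3n,\C)$ with $n$ even, for any $n$ above a universal constant. The embeddings are Anosov and infinitesimally rigid.
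\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed orientable hyperbolic three-manifold and $\Gamma=\pi_1(M)$. We fix a lift of the holonomy \cite{Culler} and view $\Gamma$ as a lattice in $SL_2(\C)$. Representations of $SL_2(\C)$ restrict to discrete and faithful representations of $\Gamma$ in larger Lie groups. Our question is whether $\Gamma$ has others that are essentially different, that is, whose image is Zariski dense in a larger simple group.

For a fixed target, most of what is known points towards rigidity. Kapovich \cite{Kapovich} and Scannell \cite{Scannell} found infinite families of Dehn fillings that are locally rigid in $SO(4,1)$, and Heusener and Porti \cite{HP} did the same in $SL(4,\mathbf R)$. Francaviglia and Porti \cite{FP} proved a global result: for infinitely many fillings on a hyperbolic two-bridge knot, the holonomy is the only discrete and faithful representation in $SO_0(4,1)$.

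The examples in the opposite direction need either a special manifold or a target that varies with the manifold. Bending \cite{JM} requires a totally geodesic surface, and the flexible manifolds of Cooper, Long and Thistlethwaite \cite{CLT} are rare in the census; see \cite{Lee,Monroe} for recent work on particular manifolds. Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} construct Anosov representations of all cubulated hyperbolic groups, hence of every $\Gamma$ \cite{BW}, in a dimension that depends on the group.

Here we show that a single target works for all $M$, without passing to a finite cover. We use the following form of the Anosov condition, which is equivalent to the one in \cite{Labourie,GW} by \cite{KLP,BPS}. Singular values are denoted by $\sigma_1\geq\sigma_2\geq\cdots$, and word length by $|g|$.

\begin{dfn}
A linear representation $\rho$ of $\Gamma$ is \emph{projective Anosov} if there is $c>0$ such that $\sigma_1(\rho(g))\geq c\,e^{c|g|}\sigma_2(\rho(g))$ for all $g\in\Gamma$.
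\end{dfn}

As $\Gamma$ is torsion-free, such a representation is discrete and faithful. Set
$$
G_n=SO(3n,\C)\ \text{ for $n$ odd},\qquad G_n=Sp(3n,\C)\ \text{ for $n$ even},
$$
both acting on $\C^{3n}$, and let $\g$ be the Lie algebra of $G_n$.

\begin{thm}\label{thm:main}
There is an integer $n_0$ with the following property. For every $n\geq n_0$ and every closed orientable hyperbolic three-manifold $M$, there is a representation $\rho:\pi_1(M)\to G_n$ such that:
\begin{enumerate}
\item $\rho$ is projective Anosov, in particular discrete and faithful;
\item the image of $\rho$ is Zariski dense in the complex algebraic group $G_n$;
\item $H^1(M,\g_{\operatorname{Ad}\rho})=0$.
\end{enumerate}
\end{thm}

Thus there is a universal dimension at which global rigidity in the sense of \cite{FP} fails for every manifold. We know of no earlier result giving such embeddings of all these groups in one simple group of higher rank. The theorem also bears on \cite[Questions 21 and 22]{Wienhard}, about components of Anosov representations.

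\begin{cor}
For $n\geq n_0$ and every $M$, the space $\operatorname{Hom}(\pi_1(M),G_n)$ has a connected component consisting of Zariski dense Anosov representations. This component is a single conjugacy class, and it contains a representation defined over a number field.
\end{cor}

Indeed, the conjugacy class of $\rho$ is Zariski open by Weil's theorem \cite{Weil}, and closed because $\rho$ is irreducible. It is therefore a component of a variety defined over $\mathbf Q$.

Theorem~\ref{thm:main} is the union of Theorems~\ref{thm:flat}, \ref{thm:anosov} and~\ref{thm:dense}. Let us explain the idea. We start with the representation
$$
W=\operatorname{Sym}^{n-1}\C^2\otimes\overline{\operatorname{Sym}^2\C^2}
$$
of $SL_2(\C)$. It preserves a bilinear form, so it takes values in $G_n$. No irreducible summand of $\g$ is isomorphic to its complex conjugate, and hence the Laplacian on $\g$-valued forms has a spectral gap that is independent of $M$ and $n$.

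Let $\gamma$ be a shortest closed geodesic of $M$. The moduli of its eigenvalues on $W$ have multiplicities $1,2,3,3,\dots,3,3,2,1$. In a punctured tube around $\gamma$ we write down another flat connection, whose meridian is still trivial, but for which these multiplicities are
$$
1,3,2,3,\dots,3,2,3,1 .
$$
The main observation is that, at a fixed distance from $\gamma$, the two connections differ by $O(\sqrt{\log n/n})$. We correct this error on the exterior of the tube and fill the tube back in. In Thurston's Dehn filling theorem the small parameter comes from the length of the slope. Here it comes from the dimension of the representation, and that is why no hypothesis on $M$ is needed. The largest weight is unchanged, which leads to the Anosov property. The two lists of weights differ by a matrix of rank two, which leads to Zariski density.

Some ingredients are borrowed. The spectral gap goes back to Matsushima, Murakami and Raghunathan \cite{MM,Raghunathan}; see also \cite{BV}. Flat connections on a solid torus with central meridian and nonstandard weights appear in physics as conical defects \cite{CGGR}. The correction of an approximate solution by a contraction follows the pattern of Taubes' gluing \cite{Taubes}.

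We have not computed $n_0$. The method does not apply to $SO(k,1)$ with $k\geq4$, whose Lie algebra contains the self-conjugate module $\mathbf R^{3,1}$.

Section~\ref{sec:model} describes the model in the tube and Section~\ref{sec:linear} contains the linear estimates. The representation is constructed in Section~\ref{sec:construction}. We prove that it is Anosov in Section~\ref{sec:anosov} and Zariski dense in Section~\ref{sec:dense}.

\section{The model around a shortest geodesic}\label{sec:model}

The letters $C$ and $c$ stand for positive constants that may change from line to line and \emph{depend neither on $M$ nor on $n$}. We always assume that $n$ exceeds a universal constant, and we put
$$
\nu=\frac{n+1}2,\qquad \eps=\sqrt{\frac{\log n}{n}},\qquad \delta=\eps\log n .
$$

\subsection{The tube}

Let $\gamma$ be a shortest closed geodesic of $M$, of length $\ell$. It is an isometrically embedded circle, since a shortcut would produce a shorter essential loop. For the same reason, distinct lifts of $\gamma$ to $\HH$ are at distance at least $\ell/2$. Using the Margulis lemma when $\ell$ is small, we see that they are at distance at least $s_0$, for a universal $s_0\in(0,1]$.

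We work in the upper half-space $\HH=\{(z,h)\mid z\in\C,\ h>0\}$, and assume that the axis $\{z=0\}$ is a lift of $\gamma$. The next lemma fixes the radius of our tube. It is an elementary avoidance result of the kind studied in \cite{PP}.

\begin{lem}\label{lem:line}
There is a universal $r\in(0,s_0/20]$ such that, for some $z_0\neq0$, the vertical line over $z_0$ stays at distance more than $2r$ from all lifts of $\gamma$ other than the axis.
\end{lem}

\begin{proof}
Choose an integer $q$ with $10q(1+2s_0^{-1}\log q)<q^2$. Set $\eta=s_0/(12q)$ and define $r$ by $\sinh 2r=\eta/q$. We construct nested closed squares $Q_k\subset\C$ of side $\eta q^{-k}$, such that $Q_k\times[q^{-k},\infty)$ stays at distance more than $2r$ from the other lifts. We can start with $Q_0=[\eta,2\eta]\times[0,\eta]$.

The $2r$-neighborhood of $Q_k\times[q^{-k-1},q^{-k}]$ lies within $s_0/4$ of a segment of length $\log q$. Hence it meets at most $1+2s_0^{-1}\log q$ lifts. Each of them projects into a line in $\C$. If a point of height at most $q^{-k}$ is within $2r$ of the lift, its projection is within $\eta q^{-k-1}$ of that line. Divide $Q_k$ into $q^2$ equal squares. Each lift rules out at most $10q$ of them, so one is left to serve as $Q_{k+1}$. Finally take $z_0\in\bigcap Q_k$.
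\end{proof}

Let $\varrho$ be the distance to $\gamma$ in $M$. We define the tube, its boundary, its exterior and a thin collar by
$$
V=\{\varrho\leq r\},\quad T=\{\varrho=r\},\quad N=\{\varrho\geq r\},\quad
\mathcal C=\{r\leq\varrho\leq r+1/n\}.
$$
The lift of $T$ around the axis is $\widetilde T=\{|z|=h\sinh r\}$, on which we use the coordinate $\zeta=\log z=t+i\theta$. The group $\C^*$ acts by the isometries $(z,h)\mapsto(\lambda z,|\lambda|h)$, and it is simply transitive on $\widetilde T$.

\subsection{The standard flat bundle}

Let $S_m=\operatorname{Sym}^m\C^2$, realized as the polynomials of degree at most $m$ in a variable $w$. Each point $x=(z,h)$ determines, $SL_2(\C)$-equivariantly, a Hermitian norm $|\cdot|_x$ on $S_m$, with orthonormal basis
$$
e_k=\binom mk^{1/2}h^{m/2-k}(w-z)^k,\qquad 0\leq k\leq m .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:eval}
|f(w)|\leq |f|_x\left(\frac{h^2+|w-z|^2}{h}\right)^{m/2},\qquad f\in S_m .
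\end{equation}
The invariant bilinear form of $S_m$ pairs $w^k$ with $w^{m-k}$. It is symmetric for $m$ even and alternating for $m$ odd.

Set $U=S_{n-1}$ and $W=U\otimes\overline{S_2}$. We identify $G_n$ with the identity component of the isometry group of the bilinear form of $W$. The adjoint for a bilinear form is written $Z^\dagger$, so that $\g=\{Z\mid Z^\dagger=-Z\}$. The Hermitian adjoint is written $Z^*$, and it preserves $\g$.

For endomorphisms, $|Z|$ always means the \emph{Hilbert--Schmidt} norm, which is submultiplicative and dominates the operator norm. We write $\|Z\|_{x,y}$ for the operator norm from $|\cdot|_x$ to $|\cdot|_y$. Note that $\|Z^\dagger\|_{x,y}=\|Z\|_{y,x}$.

An oriented geodesic determines a splitting $W=W_0\oplus\dots\oplus W_{n+1}$, orthogonal at each of its points. When we move a distance $s$ along the geodesic, the norm on $W_j$ is multiplied by $e^{(\nu-j)s}$. We call $j$ the \emph{level}. The dimensions of the levels are
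\begin{equation}\label{eq:mult}
1,2,3,3,\dots,3,3,2,1 .
\end{equation}
For the downward vertical line over $z$, the space $W_j$ is spanned by the vectors $(w-z)^k\otimes(\bar w-\bar z)^b$ with $k+b=j$. In particular $\|1\|_{x,y}=e^{\nu\dist(x,y)}$.

The trivial bundle $\HH\times W$ descends to a Hermitian bundle on $M$ with a flat connection $\nabla$. The letter $d$ denotes the exterior derivative of $\nabla$ on forms valued in $\g$ or $\End W$. We write $\nabla=\nabla^u+\Psi$, where $\nabla^u$ is unitary and $\Psi$ is a Hermitian one-form. The form $\Psi$ is $\nabla^u$-parallel, and $\Psi(v)$ is the infinitesimal translation in the direction $v$.

\subsection{Changing one weight}

Differentiation identifies $U$ with the quotient of $S_n$ by the constants. We shall see that $U$ can also be identified, almost in the same way, with $S_n/\C w$. For $z\neq0$ define $\Phi_z:S_n\to U$ by
$$
\Phi_zf=f'-\frac1z\Big(f-\frac{w-z}{n}f'\Big)+\Big(1-\frac1n\Big)f(z)\frac{w-z}{z^2}.
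$$
Then $\Phi_z(w)=0$. Let $\int_z:U\to S_n$ be the primitive that vanishes at $z$, and set $J_z=\Phi_z\circ\int_z$. In the orthonormal basis of $U$ at $(z,h)$,
\begin{equation}\label{eq:J}
J_ze_k=e_k-\frac{h}{nz}\sqrt{\frac{n-1-k}{k+1}}\;e_{k+1}.
\end{equation}
Thus $J_z$ is invertible, $\Phi_z$ induces an isomorphism $S_n/\C w\to U$, and $|J_z-1|\leq C\eps$ on $\widetilde T$.

Put $\alpha_+=-(\partial_z\Phi_z)\circ\int_z\circ J_z^{-1}\,dz$. The sections $z\mapsto\Phi_zf$ are parallel for $\nabla+\alpha_+$. Differentiating the formula for $\Phi_z$, we get for $f\in U$
$$
-z\,(\partial_z\Phi_z)\Big(\int_zf\Big)=(J_z-1)f+\frac fn-\Big(1-\frac1n\Big)f(z)\frac{w-z}{z}.
$$
On $\widetilde T$ the last two terms are operators of Hilbert--Schmidt norm at most $Cn^{-1/2}$. Hence $|\alpha_+|\leq C\eps$ there.

Let $\pi_0,\pi_1,\pi_2$ be the projections of $\overline{S_2}$ associated with the basis $1,\bar w,\bar w^2$. They are bounded by $C$ on $\widetilde T$, and $\pi_2^\dagger=\pi_0$.

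\begin{dfn}
The \emph{model connection} on the complement of the axis is
$$
\nabla'=\nabla+\alpha,\qquad \alpha=\alpha_+\otimes\pi_2-\alpha_+^\dagger\otimes\pi_0 .
$$
\end{dfn}

The form $\alpha$ takes values in $\g$, and $|\alpha|\leq C\eps$ on $\widetilde T$. The connection $\nabla'$ is flat with trivial holonomy around the axis, since it has the space of global parallel sections
\begin{equation}\label{eq:Wprime}
W'=\big((S_n/\C w)^*\otimes1\big)\oplus\big(U\otimes\bar w\big)\oplus\big((S_n/\C w)\otimes\bar w^2\big).
\end{equation}
By homogeneity of $\Phi_z$, the form $\alpha$ is $\C^*$-invariant, so it descends to $T$. The induced action of $\lambda\in\C^*$ multiplies the class of $w^k$ in $S_n/\C w$ by $\lambda^{(n+1)/2-k}$. (For $n$ even, the action on $W$ is defined up to a sign, which plays no role.)

The monomials and their duals give a basis of $W'$. We say that a basis vector has level $j$ if $e^t\in\C^*$ multiplies it by $e^{(\nu-j)t}$. The levels in the three summands of \eqref{eq:Wprime} are
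$$
\{0,1,\dots,n-2\}\cup\{n\},\qquad\{1,\dots,n\},\qquad\{1\}\cup\{3,4,\dots,n+1\},
$$
so their dimensions are
\begin{equation}\label{eq:multprime}
1,3,2,3,\dots,3,2,3,1 .
\end{equation}

Let $X$ be the $\nabla$-parallel section of $\g$ that multiplies $w^k\otimes\bar w^b$ by $\nu-k-b$. Let $X'$ be the $\nabla'$-parallel section that acts by $\nu-j$ on level $j$ of $W'$. Both generate the action of $e^t$, so $X'-X=\alpha(\partial_t)$ and
\begin{equation}\label{eq:XX}
|X'-X|\leq C\eps\quad\text{on }\widetilde T .
\end{equation}
We shall also use
$$
\mathbf J_z=(J_z^\dagger)^{-1}\otimes\pi_0+1\otimes\pi_1+J_z\otimes\pi_2,
$$
which satisfies $|\mathbf J_z^{\pm1}-1|\leq C\eps$ on $\widetilde T$.

\subsection{The two centralizers}\label{sub:centralizers}

Fix $x_0\in\widetilde T$ and use the action of $\C^*$ to identify sections of $\g$ over $\widetilde T$ with functions valued in the fibre at $x_0$. Let $B=1\otimes(\pi_0-\pi_2)$, which commutes with $X$ and $X'$. In this trivialization the connection form of $\nabla$ is $\ad(X-B)\,d\zeta+\ad B\,d\bar\zeta$. As $\ad B$ has eigenvalues $0,\pm1,\pm2$, we can change the trivialization by $e^{2i\theta\ad B}$. We call the result the \emph{twisted trivialization}. In it, the connection forms of $\nabla$ and $\nabla'$ are
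$$
L\,d\zeta\quad\text{and}\quad L'\,d\zeta,\qquad\text{where } L=\ad X(x_0),\quad L'=\ad X'(x_0).
$$
The spectral projections of $\ad B$ are bounded by $C$, so this change distorts norms by a bounded factor.

Give $\g$ the inner product that agrees with the Hilbert--Schmidt one on each eigenspace of $\ad B$ and makes these eigenspaces orthogonal. It is uniformly equivalent to the original one. Let $L^+$ be the corresponding pseudo-inverse of $L$, so that $1-L^+L$ and $LL^+$ are the orthogonal projections onto $\ker L$ and $\operatorname{im}L$. It commutes with $\ad B$.

\begin{lem}\label{lem:centralizer}
\begin{itemize}
\item[(a)] $|L^+Z|\leq C|Z|$ for all $Z\in\g$.
\item[(b)] There is a linear isomorphism $\iota:\ker L\to\ker L'$, commuting with $\ad B$, such that $|\iota Y-Y|\leq C\eps|Y|$.
\item[(c)] On $\widetilde T$ we have $[X,X^*]=-\sinh(2r)\,\Psi(\partial_\varrho)$.
\end{itemize}
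\end{lem}

\begin{proof}
Identify the fibres along a radial segment by means of $\nabla^u$, and let $I_0=-\Psi(\partial_\varrho)$. On the axis, $X$ is the infinitesimal translation in a direction orthogonal to the segment. So there $X=\frac12(I_++I_-)$, where $[I_0,I_\pm]=\pm I_\pm$, $[I_+,I_-]=2I_0$ and $I_+^*=I_-$. Since $X$ is $\nabla$-parallel, on $\widetilde T$ it is the conjugate of this operator by $e^{rI_0}$:
$$
X=\tfrac12(e^rI_++e^{-r}I_-).
$$
This gives (c).

Under this $\mathfrak{sl}_2$-triple, $\g$ is a Hilbert--Schmidt orthogonal sum of irreducible modules of integer spin. On a module of spin $l$, the kernel of $L$ is a line. Use orthonormal weight coordinates $u_m$, $|m|\leq l$, and let $a_m^2=(l-m)(l+m+1)$. Then
$$
4|Lu|^2=\sum_m(e^{2r}a_m^2+e^{-2r}a_{m-1}^2)|u_m|^2+2\operatorname{Re}\sum_ma_ma_{m+1}u_m\bar u_{m+2}.
$$
For $m\leq l-2$ we have
\begin{multline*}
2a_ma_{m+1}|u_mu_{m+2}|\leq e^{2r}(l-m-1)(l+m+1)|u_m|^2\\
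+e^{-2r}(l-m)(l+m+2)|u_{m+2}|^2 .
\end{multline*}
Hence, on the hyperplane $u_l=0$,
$$
4|Lu|^2\geq\sum_m\big(e^{2r}(l+m+1)-e^{-2r}(l+m)\big)|u_m|^2\geq|u|^2 .
$$
So the nonzero singular values of $L$ are at least $1/2$. In other words $\dist(Z,\ker L)\leq2|LZ|$, which proves (a).

If $Z\in\ker L'$, then $|LZ|\leq C\eps|Z|$ by \eqref{eq:XX}. Therefore $1-L^+L:\ker L'\to\ker L$ is injective and moves $Z$ by at most $C\eps|Z|$. The centralizers of $X$ and $X'$ in $\g$ are isomorphic, because passing from \eqref{eq:mult} to \eqref{eq:multprime} only interchanges a factor $\mathfrak{gl}_2$ with a factor $\mathfrak{gl}_3$. So this map is bijective, and we let $\iota$ be its inverse.
\end{proof}

\section{Uniform estimates for the Laplacian}\label{sec:linear}

Let $D=d+d^*$ and $\Delta=D^2$, acting on $\g$-valued forms. The aim of this section is Proposition~\ref{prop:green}, which bounds $D^{-1}$ with a loss of only $\log n$.

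\subsection{The spectral gap}

There is an orthogonal decomposition
$$
\End W=\bigoplus_{0\leq p\leq n-1,\ 0\leq q\leq2}E_{p,q},\qquad E_{p,q}=S_{2p}\otimes\overline{S_{2q}} .
$$
The summand $S_{2p}\subset\End S_m$ is generated by the $p$-th power of a nilpotent element of $\mathfrak{sl}_2$. Hence $\dagger$ acts on $E_{p,q}$ by $(-1)^{p+q}$, and $\g$ is the sum of the $E_{p,q}$ with $p+q$ odd. In particular $p\neq q$ for all summands of $\g$.

In a suitably oriented orthonormal frame, the components of $\Psi$ act on $E_{p,q}$ as $\Psi_k=A_k'-A_k''$. Here $A'$ and $A''$ are the angular momentum operators of the two factors, of spins $p$ and $q$. Since $A=A'+A''$ has spins at most $p+q$,
\begin{equation}\label{eq:casimir}
\sum_k\Psi_k^2=2p(p+1)+2q(q+1)-\sum_kA_k^2\ \geq\ (p-q)^2+p+q .
\end{equation}

\begin{lem}\label{lem:gap}
On $E_{p,q}$-valued forms, over $M$ or $\HH$, we have $\Delta\geq(p-q)^2$. In particular $\Delta\geq1$ on $\g$-valued forms. Moreover, for $p$ above a universal constant, $\Delta=(\nabla^u)^*\nabla^u+\mathcal Z$ with $p^2/4\leq\mathcal Z\leq Cp^2$.
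\end{lem}

\begin{proof}
Let $\Delta^u\geq0$ be the Hodge Laplacian of $\nabla^u$. Let $\mathsf e_k$ and $\mathsf i_k$ denote exterior and interior multiplication in the frame. As $\Psi$ is parallel and Hermitian, the cross terms in $\Delta$ cancel, and we get the formula of \cite{MM}:
$$
\Delta=\Delta^u+\sum_k\Psi_k^2+\sum_{k,m}\mathsf e_k\mathsf i_m[\Psi_k,\Psi_m].
$$
We have $[\Psi_1,\Psi_2]=iA_3$, and cyclically. So the last sum is $-\sum_k\Sigma_kA_k$, where $\Sigma$ is the angular momentum on the exterior algebra, whose spins are $0$ and $1$. On spin $1$ tensored with spin $l$, the largest eigenvalue of $\sum_k\Sigma_kA_k$ is $l$. As $l\leq p+q$, the first claim follows from \eqref{eq:casimir}. For the last claim, use the Weitzenb\"ock formula for $\Delta^u$, whose curvature term is $O(p)$.
\end{proof}

\begin{lem}\label{lem:parametrix}
There are invariant integral operators $P$ and $R$ on $\g$-valued forms on $\HH$ with $DP=1-R$. Their kernels vanish for $s=\dist(x,y)>1$, and have operator norms at most $Cs^{-2}$ and $C$ respectively.
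\end{lem}

\begin{proof}
It suffices to bound the kernel of $D^{-1}$ by $Cs^{-2}$ for $s\leq1$. Then $P$ is obtained by multiplying this kernel by a cutoff function of $s$ that equals $1$ near $0$. We can treat each $E_{p,q}$ separately. For a single $(p,q)$ the bound holds because $D^{-1}$ is an invariant pseudodifferential operator of order $-1$. So assume that $p$ is large.

By Lemma~\ref{lem:gap} and Kato's inequality, the kernel of $\Delta^{-1}$ is dominated by the Green function of the scalar Laplacian plus $p^2/4$. The latter is at most $e^{-ps/2}/(4\pi s)$. Rescale the ball around $x$ of radius $\min(s/2,1/p)$ to unit size. In a frame of the bundle induced by a local frame of $\HH$, the connection form of $\nabla^u$ and its derivatives are $O(p)$. So after rescaling, $\Delta$ is the scalar Laplacian plus lower order terms whose coefficients have bounded operator norm. The interior gradient estimate for such a system does not depend on the rank. As $\Psi=O(p)$, the kernel of $D^{-1}=D\Delta^{-1}$ is at most $C(s^{-1}+p)e^{-ps/4}s^{-1}\leq Cs^{-2}$.
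\end{proof}

\subsection{The Green operator}

Put $\ell_1=\min(1,\ell)$. For a function $f\geq0$ on $M$, define
$$
[f]_2=\sup_{x\in M}\Big(\frac1{\ell_1}\int_Me^{-\dist(x,y)}f(y)^2\,dy\Big)^{1/2},\qquad [f]=\sup f+[f]_2 .
$$
The weight takes care of large $\ell$ and the factor $1/\ell_1$ takes care of small $\ell$. Convolutions below are performed on $\HH$.

\begin{lem}\label{lem:norms}
\begin{itemize}
\item[(a)] If $f$ is supported within distance $3$ of $\gamma$, then $[f]\leq C\sup f$.
\item[(b)] Let $k\geq0$ be a radial kernel supported in the unit ball. Then $[k*f]_2\leq C\|k\|_{L^1}[f]_2$, and similarly for $[\,\cdot\,]$.
\item[(c)] If moreover $k\leq C$, then $[k*f]\leq C[f]_2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\gamma(0)$ be a point of $\gamma$ closest to $x$. As $\gamma$ is isometrically embedded, $\dist(x,\gamma(t))\geq|t|/2$ for $|t|\leq\ell/2$. So the integral of $e^{-\dist(x,\cdot)}$ over the $3$-neighborhood of $\gamma$ is at most $C\ell_1$, which gives (a).

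Assertion (b) follows from $(k*f)^2\leq\|k\|_{L^1}\,k*f^2$, since the weight varies by a bounded factor on a unit ball.

By the Margulis lemma, a unit ball of $\HH$ maps to $M$ with multiplicity at most $C/\ell_1$. So $\sup k*f\leq C[f]_2$ by Cauchy--Schwarz, and (c) follows.
\end{proof}

We measure forms as if the collar had width one. On $\mathcal C$, write $\omega=\omega_1+n\,d\varrho\wedge\omega_2$ with $\omega_1,\omega_2$ tangential, and set $|\omega|_*^2=|\omega_1|^2+|\omega_2|^2$. Elsewhere set $|\omega|_*=|\omega|$. Define
$$
\|\omega\|=[\,|\omega|_*\,].
$$
Then $\|\omega\wedge\omega'\|\leq C\|\omega\|\,\|\omega'\|$. Forms on $N$ are extended by zero to $M$.

Let $K=d^*\Delta^{-1}$ on $M$, so that $dK+Kd=1$.

\begin{prop}\label{prop:green}
If $\omega$ is a bounded $\g$-valued form on $M$, then $K\omega$ is continuous and
$$
[\,|K\omega|\,]\leq C\log n\,\|\omega\| .
$$
\end{prop}

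\begin{proof}
Continuity is elliptic regularity. Since $K$ is the component of $D^{-1}$ that lowers the degree, it is enough to estimate $D^{-1}$. From $DP=1-R$ and its adjoint we get, on $M$,
$$
D^{-1}=P+P^*R+R^*D^{-1}R .
$$
We have $|\omega|\leq|\omega|_*+n\mathbf 1_{\mathcal C}\|\omega\|$. The preimage of $\mathcal C$ meets a ball of radius $s\leq1$ in $\HH$ in volume at most $C\min(s^3,s^2/n)$. So the convolution of $n\mathbf 1_{\mathcal C}$ with $s^{-2}\mathbf 1_{s\leq1}$ is at most $C\log n$. By Lemma~\ref{lem:norms} (a) and (b), the forms $P\omega$, $R\omega$ and $P^*R\omega$ satisfy the required bound.

For the last term let $\psi=e^{-\dist(x,\cdot)/2}$. Lemma~\ref{lem:gap} gives, for a form $\beta$,
$$
\|\psi\beta\|_{L^2}\leq\|D(\psi\beta)\|_{L^2}\leq\|\psi D\beta\|_{L^2}+\tfrac12\|\psi\beta\|_{L^2}.
$$
Hence $[\,|D^{-1}R\omega|\,]_2\leq2[\,|R\omega|\,]_2$, and we conclude by Lemma~\ref{lem:norms} (c).
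\end{proof}

\section{Construction of the representation}\label{sec:construction}

A function of $t$ with values in $\ker L$ or $\ker L'$ is viewed as a section of $\g$ over $\widetilde T$, through the twisted trivialization. When we speak of such a function on $T$, we mean that this section descends to $T$. The notation $\beta|_T$ means the pull-back of a form to $T$.

\begin{thm}\label{thm:flat}
There are a continuous $\g$-valued one-form $a$ on $N$ and a continuous function $Y'(t)\in\ker L'$ on $T$ such that $\nabla+a$ is flat and
$$
a|_T=\alpha+Y'(t)\,dt,\qquad |a|_*\leq C\delta,\qquad|Y'|\leq C\delta .
$$
The holonomy of $\nabla+a$ factors through a representation $\rho:\Gamma\to G_n$, and $H^1(M,\g_{\operatorname{Ad}\rho})=0$.
\end{thm}

We work with continuous forms whose distributional exterior derivative is continuous. By mollification, the Leibniz rule, Stokes' theorem and restriction to $T$ are valid for them. If such a connection has zero curvature, the curvatures of its mollifications tend to zero uniformly. So its parallel transport is homotopy invariant, and it has local parallel frames of class $C^1$.

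\subsection{The flat connection}

The next lemma says that a nearly closed form on the tube is, on the boundary, nearly cohomologous to one of the form $Y(t)\,dt$.

\begin{lem}\label{lem:torus}
Let $b$ be a continuous $\g$-valued one-form on $V$ with $db$ continuous. There are a section $u$ and a function $Y(t)\in\ker L$ on $T$, both continuous and $\C$-linear in $b$, such that
$$
e=b|_T-du-Y\,dt
$$
is continuous and
$$
|u|+|Y|\leq C\sup_V|b|,\qquad|e|\leq C\sup_V|db| .
$$
\end{lem}

We prove it in Subsection~\ref{sub:torus}.

Let $\mathcal B$ be the complex Banach space of continuous $\g$-valued two-forms $\omega$ on $N$ such that $d\omega$ is continuous on $N$ and $\omega|_T=0$. Its norm is $\|\omega\|_{\mathcal B}=\|\omega\|+\|d\omega\|$. Because $\omega|_T=0$, extension by zero commutes with $d$.

For a form $\beta$ on $T$, let $\widehat\beta$ be its pull-back to $\mathcal C$ by the radial projection, the fibres being identified by radial $\nabla$-transport. This operation commutes with $d$ and with products. The transport distorts $\End W$ by at most $e^{2\nu/n}$, so $|\widehat\beta|\leq C\sup|\beta|$. Fix a cutoff $\chi(\varrho)$ that equals $1$ near $r$, vanishes near and beyond $r+1/n$, and has $|\chi'|\leq Cn$. By Lemma~\ref{lem:norms} (a),
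\begin{equation}\label{eq:hat}
\|\chi\widehat\beta\|+\|d\chi\wedge\widehat\beta\|\leq C\sup|\beta| .
\end{equation}

Given $\omega\in\mathcal B$, set $b=K\omega$. Then $db=\omega-Kd\omega$, which equals $-Kd\omega$ on $V$. Let $u,Y,e$ be given by Lemma~\ref{lem:torus}, and define on $N$
$$
Q\omega=b-d(\chi\widehat u)-\chi\widehat e=b-\widehat u\,d\chi-\chi\big(\widehat{b|_T}-\widehat{Y\,dt}\big).
$$
Thus $Q\omega|_T=Y\,dt$. As $LY=0$, the form $Y\,dt$ is closed, and $de=-(Kd\omega)|_T$. Therefore
$$
dQ\omega-\omega=-Kd\omega-d\chi\wedge\widehat e-\chi\,\widehat{de}.
$$
Proposition~\ref{prop:green}, Lemma~\ref{lem:torus} and \eqref{eq:hat} yield
\begin{equation}\label{eq:Q}
\sup|Y|+\|Q\omega\|\leq C\log n\,\|\omega\|,\qquad\|dQ\omega-\omega\|\leq C\log n\,\|d\omega\| .
\end{equation}

Now we replace the boundary value $Y\,dt$ by one adapted to the model. Put
$$
\vartheta=\alpha+\iota Y\,dt,\qquad\xi=\vartheta-Y\,dt,\qquad a(\omega)=Q\omega+\chi\widehat\xi .
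$$
Then $a(\omega)|_T=\vartheta$. The connection $\nabla+\vartheta=\nabla'+\iota Y\,dt$ is flat on $T$, because $L'\iota Y=0$. Hence $d\xi=-\vartheta\wedge\vartheta$, and the curvature of $\nabla+a(\omega)$ is
\begin{equation}\label{eq:curv}
F(\omega)=dQ\omega+\mathcal N(\omega),
\end{equation}
where, writing $a=a(\omega)$,
$$
\mathcal N(\omega)=d(\chi\widehat\xi)+a\wedge a=d\chi\wedge\widehat\xi-\chi\,\widehat\vartheta\wedge\widehat\vartheta+a\wedge a .
$$
The form $\mathcal N(\omega)$ is continuous, its pull-back to $T$ vanishes, and $d\mathcal N(\omega)=da\wedge a-a\wedge da$. So $\mathcal N$ is a complex polynomial map from $\mathcal B$ to itself.

Suppose $\|\omega\|_{\mathcal B}\leq\sqrt\eps/\log n$. By \eqref{eq:hat}, \eqref{eq:Q} and Lemma~\ref{lem:centralizer} (b),
$$
\sup|\xi|\leq C\eps,\qquad\sup|\vartheta|+\|a\|+\|da\|\leq C\sqrt\eps .
$$
It follows that $\|\mathcal N(\omega)\|_{\mathcal B}\leq C_0\eps$ with $C_0$ universal. By the Cauchy estimates, on the much smaller ball of radius $C_0\eps$ the derivative $\mathcal N'$ has norm at most $C\sqrt\eps\log n\leq1/2$. Thus $-\mathcal N$ is a contraction of that ball, and there is $\omega_0$ with
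$$
\omega_0+\mathcal N(\omega_0)=0,\qquad\|\omega_0\|_{\mathcal B}\leq C_0\eps .
$$
From now on $a=a(\omega_0)$, and $Y'$ is the corresponding $\iota Y$. By \eqref{eq:Q}, $\|a\|+\sup|Y'|\leq C\delta$.

\begin{lem}\label{lem:bianchi}
Let $\omega\in\mathcal B$ and $E=dQ\omega-\omega$. If $dE+[a,E]=0$, then $E=0$.
\end{lem}

\begin{proof}
We have $d\omega=-dE=[a,E]$. So \eqref{eq:Q} gives $\|E\|\leq C\delta\log n\,\|E\|$, and $C\delta\log n<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By \eqref{eq:curv}, the curvature of $\nabla+a$ is $dQ\omega_0-\omega_0$. It vanishes by the Bianchi identity and Lemma~\ref{lem:bianchi}. On each meridian $\{t=\text{const}\}$ of $T$ the connection agrees with $\nabla'$, so the meridian has trivial holonomy. Hence the flat bundle extends over $V$, and we obtain $\rho$.

By Poincar\'e duality it remains to show that $H^2(M,\g_{\operatorname{Ad}\rho})=0$. Write $d_a=d+[a,\cdot\,]$. As $V$ is homotopy equivalent to a circle, every class is represented by a $d_a$-closed form $f\in\mathcal B$ supported in the interior of $N$. Solve $\omega+\mathcal N'(\omega_0)\omega=f$ in $\mathcal B$, and let $\dot a$ be the derivative of $a(\cdot)$ in the direction $\omega$. Differentiating \eqref{eq:curv} gives
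$$
d_a\dot a-f=dQ\omega-\omega .
$$
The left side is $d_a$-closed, so it vanishes by Lemma~\ref{lem:bianchi}. Finally $\dot a|_T=\dot Y'(t)\,dt$ with $\dot Y'(t)\in\ker L'$. This coefficient is parallel along each meridian. Extending it in a parallel way over the meridian discs, we extend $\dot a|_T$ to a closed form on $V$. So $f$ is exact on $M$.
\end{proof}

\subsection{Forms on the boundary torus}\label{sub:torus}

\begin{proof}[Proof of Lemma~\ref{lem:torus}]
We work on $\widetilde T$ in the twisted trivialization. A deck transformation acts there by a translation in $\zeta$ composed with an exponential of $\ad B$. All the operations below commute with these, so their results descend to $T$. Write $b|_T=b_0+b_1$, where $b_0$ is the average over $\theta$.

\emph{The part of average zero.} Let $b_1=p\,d\zeta+q\,d\bar\zeta$. Then $db_1=f_1\,d\zeta\wedge d\bar\zeta$ with $f_1=(\partial_\zeta+L)q-\partial_{\bar\zeta}p$. Let $\mathcal S$ be convolution on the cylinder with the integrable function $\frac1{2\pi}(\coth(\zeta/2)-\operatorname{sign}t)$. It inverts $\partial_{\bar\zeta}$ on bounded functions whose $\theta$-average is zero. For $u_1=\mathcal Sq$ we get
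$$
b_1-du_1=-(\mathcal Sf_1)\,d\zeta ,
$$
and both $u_1$ and this error satisfy the required bounds.

\emph{The average.} Write $b_0=p(t)\,d\zeta+q(t)\,dt$. Then $db_0=f_0\,dt\wedge d\zeta$ with $f_0=\partial_tp-Lq$. Set $u_0=L^+p$ and $Y=(1-L^+L)q$. We find
$$
b_0-du_0-Y\,dt=(1-LL^+)p\,d\zeta-L^+f_0\,dt .
$$
By Lemma~\ref{lem:centralizer} (a), only $(1-LL^+)p$ remains to be estimated.

The trace form identifies $\g$ isometrically with its dual, and $\operatorname{im}L$ is the annihilator of $\ker L$. So it suffices to bound $\tr(Zp(t))$ for $Z\in\ker L$ with $|Z|=1$. Such a $Z$ is $\nabla$-parallel on $\widetilde T$, and so it extends to a parallel section on $\HH$. Its norm is convex along geodesics. Hence it is at most $C$ on the totally geodesic disc $\mathbf D_t$ bounded by the meridian at $t$. By Stokes' theorem,
$$
2\pi\,|\tr(Zp(t))|=\Big|\int_{\mathbf D_t}\tr(Z\,db)\Big|\leq C\sup_V|db| .
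$$
We conclude by taking $u=u_0+u_1$.
\end{proof}

\section{The Anosov property}\label{sec:anosov}

\begin{thm}\label{thm:anosov}
The representation $\rho$ of Theorem~\ref{thm:flat} is projective Anosov.
\end{thm}

Let $\widetilde N\subset\HH$ be the preimage of $N$. The connection $\nabla+a$ has trivial holonomy on $\widetilde N$, so its transport $\TT_{xy}\in G_n$ from $x$ to $y$ is independent of the path. The transport of $\nabla$ is the identity of $W$. The proof has two steps:
\begin{itemize}
\item[--] \emph{Step 1.} When a geodesic crosses a tube, the transport between its entry and exit points is close to the identity, up to a scalar.
\item[--] \emph{Step 2.} Along any geodesic, the transport preserves a cone around level $0$, and this forces the gap between singular values to grow.
\end{itemize}

\subsection{Crossing a tube}

Let $x=(z,h)$ and $y=(z',h')$ be points of $\widetilde T$. Put $s=\dist(x,y)$ and $\tau=h'/h$. Let $\TT'_{xy}$ be the transport of $\nabla'$.

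\begin{lem}\label{lem:modeltransport}
$\|\TT'_{xy}-1\|_{x,y}\leq C\eps\,e^{\nu s}$.
\end{lem}

\begin{proof}
The transport of $\nabla+\alpha_+$ is $\Phi_{z'}\circ\int_z\circ J_z^{-1}$. From $\Phi_{z'}(w)=0$ we get $\Phi_{z'}(1)=-J_{z'}(1)/z'$. So this transport equals $J_{z'}(1-\Theta_{xy})J_z^{-1}$, where $\Theta_{xy}f$ is the constant polynomial $\frac1{z'}\int_z^{z'}f(w)\,dw$. Dualizing,
$$
\TT'_{xy}=\mathbf J_{z'}\big(1-\Theta_{xy}\otimes\pi_2-(\Theta_{yx}\otimes\pi_2)^\dagger\big)\mathbf J_z^{-1}.
$$
It is therefore enough to show that $\|\Theta_{xy}\otimes\pi_2\|_{x,y}\leq Cn^{-1/2}e^{\nu s}$.

We have $\|\pi_2\|_{x,y}=\tau\cosh^2r$ and $|z'|=\tau h\sinh r$. Integrating \eqref{eq:eval} along the segment from $z$ to $z'$,
$$
\|\Theta_{xy}\otimes\pi_2\|_{x,y}\leq C\,\frac{|z-z'|}{h}\left(\frac{h^2+|z-z'|^2}{hh'}\right)^{(n-1)/2}.
$$
Let $\kappa=e^{-s}(\tau-e^{-s})\in[0,1)$. The formula $2hh'\cosh s=h^2+h'^2+|z-z'|^2$ gives
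$$
\frac{h^2+|z-z'|^2}{hh'}=e^s(1-\kappa),\qquad
\frac{|z-z'|^2}{h^2}=(e^s-\tau)(\tau-e^{-s})\leq e^{2s}\kappa .
$$
So the norm is at most $Ce^{\nu s}\sqrt\kappa\,(1-\kappa)^{(n-1)/2}\leq Cn^{-1/2}e^{\nu s}$.
\end{proof}

For each fixed $t$, the element $Y'(t)\in\ker L'$ defines a $\nabla'$-parallel section over all of $\widetilde T$. That section preserves the levels of $W'$ and has norm at most $C\delta$ everywhere. Solving the transport equation in a $\nabla'$-parallel frame, we get
\begin{equation}\label{eq:factor}
\TT_{xy}=\Omega\,\TT'_{xy},\qquad\|\Omega^{\pm1}-1\|_{y,y}\leq e^{C\delta|\log\tau|}-1,
\end{equation}
where $\Omega$ preserves the levels of $W'$ at $y$.

\begin{prop}\label{prop:crossing}
There is $\mu\in\C^*$ such that
$$
\|\mu^{-1}\TT_{xy}-1\|_{x,y}\leq C\delta\log n\;e^{\nu s}.
$$
If $s\geq4\log n$, then moreover $\sigma_2(\mu^{-1}\TT_{xy})\leq Ce^{(\nu-1/2)s}$, for the norms at $x$ and $y$.
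\end{prop}

\begin{proof}
As $\TT_{yx}=\TT_{xy}^\dagger$, we may assume $\tau\leq1$. The distance formula gives $e^s=\tau^{-1}\cosh^2r\,(1+O(\tau))$. If $\tau\geq n^{-3}$, then $s<4\log n$, and $\mu=1$ works by \eqref{eq:factor} and Lemma~\ref{lem:modeltransport}.

For smaller $\tau$, expand $\TT'_{xy}=\sum_v\TT_v$ into rank one maps according to the monomial basis of $W'$. If $v$ has level $j$, then $\|\TT_v\|_{x,y}=c_v\tau^{j-\nu}$, with $c_v$ independent of $y$. The basis vectors in one summand of \eqref{eq:Wprime} transform by distinct characters under rotations around the axis. So $\TT_v$ is recovered from $\TT'_{xy}$ by applying some $1\otimes\pi_b$ and taking a Fourier coefficient as $y$ rotates. For $\tau\leq1/n$, the quantity $e^{\nu s}$ is comparable to $\tau^{-\nu}\cosh^{2\nu}r$, with universal constants. Applying Lemma~\ref{lem:modeltransport} at $\tau=1/n$, we deduce that $c_v\leq Cn^j\cosh^{2\nu}r$.

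Let $\TT_0$ be the only term of level $0$, and assume $\tau\leq n^{-3}$. Then
$$
\|\TT'_{xy}-\TT_0\|_{x,y}\leq C\sum_{j\geq1}(n\tau)^je^{\nu s}\leq Cn\tau\,e^{\nu s}.
$$
The map $\Omega$ acts on level $0$ by a scalar $\mu$, with $|\mu|^{-1}\leq\tau^{-C\delta}$. Hence
$$
\|\mu^{-1}\TT_{xy}-\TT_0\|_{x,y}\leq Cn\tau^{1-2C\delta}e^{\nu s}\leq C\tau^{1/2}e^{\nu s}.
$$
Together with Lemma~\ref{lem:modeltransport}, these two estimates give the first claim. The second one follows because $\TT_0$ has rank one.
\end{proof}

\subsection{Growth of singular values}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
Put $\eta=\delta\log n$ and fix $o\in\widetilde N$. The singular values of $\rho(g)$ are, up to factors independent of $g$, those of the transport from $g^{-1}o$ to $o$. Call \emph{exterior length} of a geodesic segment the length of its intersection with $\widetilde N$. For all but finitely many $g$, we can cut the segment from $g^{-1}o$ to $o$ into pieces with endpoints in $\widetilde N$, of lengths $s_i\geq1$ and of exterior length at most $2$. The tubes are at distance at least $s_0/2$ from each other, so each piece meets at most $C$ of them.

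Consider a subsegment $[x,y]\subset\widetilde N$ of a piece. The distance to a lift of $\gamma$ is convex along it, so its total variation in each collar is at most $2/n$. Thus the integral of the norm of $a$ on the unit tangent vector is at most $C\delta$. By variation of constants,
$$
\|\TT_{xy}-1\|_{x,y}\leq C\delta\,e^{\nu\dist(x,y)} .
$$
We combine this with Proposition~\ref{prop:crossing} for the subsegments inside the tubes. For the $i$-th piece $[x,y]$, we find a scalar multiple $\Lambda_i$ of the transport with
$$
\|\Lambda_i-e^{-\nu s_i}\|_{x,y}\leq C\eta .
$$
From the norm at $x$ to the norm at $y$, the map $e^{-\nu s_i}$ is an isometry on $W_0$, and it contracts the other levels at least by the factor $e^{-1}$. It follows that $\Lambda_i$ preserves the cone $\{|v_{>0}|\leq|v_0|\}$, where subscripts denote components by level. In this cone it multiplies $|v_0|$ by at least $1-C\eta$. Also $\sigma_1(\Lambda_i)\leq1+C\eta$ and $\sigma_2(\Lambda_i)\leq1/2$.

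If $s_i$ exceeds a large multiple of $\log n$, then the piece contains a crossing of length at least $cs_i\geq4\log n$. In that case Proposition~\ref{prop:crossing} also gives $\sigma_2(\Lambda_i)\leq Ce^{-cs_i}$.

Let $\Lambda$ be the product of the $\Lambda_i$. The cone shows that $\sigma_1(\Lambda)\geq\prod_i(1-C\eta)$. Since $\sigma_1\sigma_2$ is submultiplicative,
$$
\frac{\sigma_2(\Lambda)}{\sigma_1(\Lambda)}\leq\prod_i(1+C\eta)\,\sigma_2(\Lambda_i)\leq\exp\Big(-\frac{c}{\log n}\sum_is_i\Big).
$$
As $\sum s_i=\dist(g^{-1}o,o)$ is comparable to $|g|$, the theorem follows.
\end{proof}

\section{Zariski density}\label{sec:dense}

\begin{thm}\label{thm:dense}
The image of $\rho$ is Zariski dense in $G_n$.
\end{thm}

Let $y\in\widetilde T$ be the point over the number $z_0$ of Lemma~\ref{lem:line}, and let $\rho$ act on the fibre $W$ at $y$. Let $H$ be the Zariski closure of its image, with Lie algebra $\h\subset\g$. We show first that $\h$ is irreducible. Then we find two elements of $\h$, with the multiplicities \eqref{eq:multprime} and \eqref{eq:mult}, and we subtract them.

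Apply \eqref{eq:factor} to the powers of $\gamma$. We see that $\rho(\gamma)$ preserves the levels of $W'$. For one orientation of $\gamma$, its eigenvalues $\lambda$ on level $j$ satisfy
\begin{equation}\label{eq:eigen}
\big|\ell^{-1}\log|\lambda|-(\nu-j)\big|\leq C\delta<1/4 .
\end{equation}
So $X'$ is a polynomial in any nontrivial power of $\rho(\gamma)$, and $\ad X'$ is a polynomial in $\operatorname{Ad}\rho(\gamma)$.

\subsection{Irreducibility}

\begin{lem}\label{lem:projection}
If $\Pi\neq0,1$ is an orthogonal projection of a fibre of $W$, then $\sum_k|[\Psi_k,\Pi]|^2\geq c\,n/\log n$.
\end{lem}

\begin{proof}
Let $(Z_i)$ be an orthonormal basis of $E_{p,q}$. The operator $\sum Z_i^*Z_i$ commutes with $SU(2)\times SU(2)$, so it is the scalar $\dim E_{p,q}/3n$. Hence every $Z\in E_{p,q}$ has operator norm at most $C\sqrt{(1+p)/n}\,|Z|$.

The projection $\Pi$ is at distance at least $1/2$ from the scalars in the operator norm. Summing over its components with $(p,q)\neq(0,0)$,
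$$
\frac12\leq C\sum\sqrt{\frac{1+p}n}\,|\Pi_{p,q}|\leq C\eps\Big(\sum(1+p)^2|\Pi_{p,q}|^2\Big)^{1/2}.
$$
By \eqref{eq:casimir}, the last sum is at most $C\sum_k|[\Psi_k,\Pi]|^2$.
\end{proof}

The following proof is a quantitative version of the argument that a flat bundle with a harmonic metric is semisimple \cite{Corlette}.

\begin{prop}\label{prop:irreducible}
The algebra $\h$ acts irreducibly on $W$.
\end{prop}

\begin{proof}
Otherwise a subgroup of finite index in $\Gamma$ preserves a proper nonzero subspace. On the corresponding finite cover $N_1$ of $N$ we get a subbundle that is parallel for $\nabla+a$. Let $\Pi$ be the orthogonal projection onto it, and put $\beta=(1-\Pi)\Psi\Pi$. Then
$$
(1-\Pi)(\nabla^u\Pi)\Pi=-\beta-(1-\Pi)a\Pi .
$$
Since $\Psi$ is $\nabla^u$-parallel, the real one-form $\tr(\Pi\Psi)$ has divergence
$$
-2|\beta|^2-2\operatorname{Re}\langle a,\beta\rangle\leq-|\beta|^2+|a|^2 .
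$$
The outward normal of $N_1$ is $-\partial_\varrho$, so
\begin{equation}\label{eq:div}
\int_{N_1}|\beta|^2\leq\int_{N_1}|a|^2+\int_{\partial N_1}\tr(\Pi\,\Psi(\partial_\varrho)).
\end{equation}
On $\partial N_1$ the subbundle is invariant under the holonomy of a power of $\gamma$, hence under $X'$. By \eqref{eq:XX},
$$
\tr(\Pi[X,X^*])=|\Pi X(1-\Pi)|^2-|(1-\Pi)X\Pi|^2\geq-C\eps^2 .
$$
By Lemma~\ref{lem:centralizer} (c), the boundary integrand in \eqref{eq:div} is at most $C\eps^2$.

We have $|a|\leq C\delta$ outside the collars, and $|a|\leq Cn\delta$ in the collars, whose width is $1/n$. Moreover $\operatorname{area}(\partial N_1)\leq C\operatorname{vol}(N_1)$, because $N$ contains the shell $r\leq\varrho\leq2r$. So \eqref{eq:div} shows that the mean of $|\beta|^2$ is at most $Cn\delta^2=C\log^3n$. But $2|\beta|^2=\sum_k|[\Psi_k,\Pi]|^2$, and this contradicts Lemma~\ref{lem:projection} for large $n$.
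\end{proof}

Being irreducible and traceless, $\h$ is semisimple. By Schur's lemma, every traceless endomorphism that normalizes $\h$ belongs to $\h$. In particular \eqref{eq:eigen} implies that $X'=X'(y)$ lies in $\h$.

\subsection{An element of rank two}

Let $W=\bigoplus W_j$ be the splitting of the vertical ray that goes down from $y$, and let $W_{\leq k}$ be the sum of the levels up to $k$. In the norm at $y$, consider the open cones
$$
\mathcal K_k=\{v\in W\mid |v_{>k}|<\tfrac12|v_{\leq k}|\}.
$$

\begin{lem}\label{lem:second}
There is a semisimple $Z\in\h$ with eigenvalues $\nu-j$, of multiplicities \eqref{eq:mult}, with the following property. For every $k$, the sum $F_k^-$ of its eigenspaces with eigenvalue less than $\nu-k$ is disjoint from $\mathcal K_k$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:line}, the ray crosses one collar and then avoids all tubes and collars. Let $v$ be parallel for $\nabla+a$ along it. The ratio $f=|v_{>k}|/|v_{\leq k}|$ satisfies
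$$
\dot f\leq-f+C|a(\partial_s)|(1+f)^2,
$$
where $s$ is arc length. The integral of $|a(\partial_s)|$ across the collar is at most $C\delta$, and afterwards $|a(\partial_s)|\leq C\delta$. So if $v$ starts in $\mathcal K_k$, then $f<1$ for all time, and
\begin{equation}\label{eq:growth}
|v(s)|\geq c\,e^{(\nu-k-C\delta)s}|v(0)| .
\end{equation}
The same argument backwards shows that $|v(s)|\leq Ce^{(\nu-k+C\delta)s}|v(0)|$ whenever $v(s)\in W_{\geq k}$.

As $N$ is compact, there are $g_i\in\Gamma$ such that $|v(i)|$ is comparable to $|\rho(g_i)v(0)|$, with constants independent of $i\in\mathbf N$ and of $v$. Since $H$ is reductive, it is self-adjoint for some Hermitian product on $W$ \cite{Mostow}. For this product,
$$
Z_i=\frac1{2i}\log\big(\rho(g_i)^*\rho(g_i)\big)\in\h .
$$
A subsequence converges to some $Z_\infty\in\h$. By the two growth estimates and the min-max principle, the eigenvalues of $Z_\infty$ are within $C\delta<1/4$ of the numbers $\nu-j$, with the multiplicities \eqref{eq:mult}. Let $Z$ be obtained from $Z_\infty$ by replacing each eigenvalue by the nearest $\nu-j$. Then $Z$ is traceless and $\ad Z$ is a polynomial in $\ad Z_\infty$. Hence $Z\in\h$.

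The space $F_k^-$ is a limit of spectral subspaces of the $Z_i$, on which $\rho(g_i)$ has norm at most $e^{(\nu-k-1/2)i}$. For large $i$ these subspaces miss $\mathcal K_k$, by \eqref{eq:growth}. As $\mathcal K_k$ is open, so does their limit.
\end{proof}

\begin{lem}\label{lem:ranktwo}
The algebra $\h$ contains a semisimple element with eigenvalues $1,0,\dots,0,-1$.
\end{lem}

\begin{proof}
Let $F_k^+$ be the sum of the levels up to $k$ of $W'$ at $y$. Write $z=z_0$, and let $U_{\leq k}\subset U$ be the polynomials of degree at most $k$. For $k\geq0$, the map $\Phi_z$ sends the polynomials of degree at most $k+1$ onto $J_zU_{\leq k}$. For $0\leq k\leq n-2$, the annihilator of $J_zU_{\leq n-2-k}$ is $(J_z^\dagger)^{-1}U_{\leq k}$. Since $W_{\leq k}=\bigoplus_bU_{\leq k-b}\otimes\bar w^b$, it follows that
$$
F_k^+\supset\mathbf J_zW_{\leq k}\qquad\text{for }0\leq k\leq n-2 .
$$
The nonzero vectors of $\mathbf J_zW_{\leq k}$ lie in $\mathcal K_k$. By Lemma~\ref{lem:second} and a dimension count,
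\begin{equation}\label{eq:transverse}
F_k^++F_k^-=W\qquad\text{for }0\leq k\leq n-2 .
\end{equation}

The stabilizers in $\h$ of the flags $F^+$ and $F^-$ are the parabolic subalgebras defined by $X'$ and $-Z$. Any two parabolic subalgebras contain a common Cartan subalgebra. Conjugating $X'$ and $Z$ inside their respective parabolic subgroups, we may therefore assume that they commute, without changing the flags.

Take a basis of common eigenvectors, and label a vector by $(j',j)$ if its eigenvalues for $X'$ and $Z$ are $\nu-j'$ and $\nu-j$. By \eqref{eq:transverse}, $j'\leq j$ whenever $j\leq n-2$. Compare the partial sums of \eqref{eq:mult} and \eqref{eq:multprime}. Among the vectors with $j\leq n-2$, exactly one has label $(1,2)$, and all the others have $j'=j$. As $X'$ and $Z$ lie in $\g$, the labels are symmetric under $(j',j)\mapsto(n+1-j',n+1-j)$, and this determines the remaining ones. Thus $X'-Z$ is the required element.
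\end{proof}

The last step is a special case of a theorem of Kostant, see \cite[Chapter~1]{Katz}. We include the short proof.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The element of Lemma~\ref{lem:ranktwo} splits $W$ as $\C v_+\oplus W^0\oplus\C v_-$, and it grades $\g=\bigoplus_{|i|\leq2}\g_i$ and $\h=\bigoplus\h_i$. In both the orthogonal and the symplectic case, evaluation at $v_+$ is an isomorphism from $\g_{-1}$ to $W^0$.

The line $\C v_+$ is invariant under $\h_{\geq0}$. By Proposition~\ref{prop:irreducible} and the Poincar\'e--Birkhoff--Witt theorem, $v_+$ generates $W$ under $\h_{<0}$. Hence $W^0=\h_{-1}v_+$, and $\h_{-1}=\g_{-1}$. Symmetrically $\h_1=\g_1$. As $\g_{\pm2}=[\g_{\pm1},\g_{\pm1}]$, the subalgebra generated by $\g_1$ and $\g_{-1}$ is an ideal of the simple algebra $\g$. So $\h=\g$, and $H=G_n$ because $G_n$ is connected.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}: finitely many lower bounds on $n$ have been used, and none of them depends on $M$.

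\end{document}
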